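\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\title{Sum-product counterexamples for large sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\sigma\in(0,1)$ we construct a compact set $A\subset[1,2]$ of Hausdorff dimension $\sigma$ with
$$
\dim (A+AA)\le \frac{15\sigma}{8},\qquad \dim\big((A+A)\times AA\big)\le\frac{11\sigma}{4}.
$$
In particular, dimension larger than $1/2$ forces neither that $A+AA$ has positive measure, nor that $(A+A)\times AA$ has dimension $1+\sigma$. We also show that the analogue of Falconer's distance conjecture for dot products is false: there are planar sets of every dimension below $5/4$ whose dot products form a null set. For the pinned forms of these problems the known thresholds, $2/3$ for $A+yA$ and $(d+1)/2$ for dot products in $\R^d$, are shown to be sharp.
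\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s and Volkmann \cite{EV} asked whether a Borel subring of $\R$ can have Hausdorff dimension strictly between $0$ and $1$. It cannot, by Edgar and Miller \cite{EM} and by Bourgain \cite{Bourgain}. Bourgain's proof goes through the discretized sum-product conjecture of Katz and Tao \cite{KT}. What remains is the quantitative question of how much a set of dimension $\sigma$ must grow under addition and multiplication.

Explicit exponents in the discretized problem were first given by Guth, Katz and Zahl \cite{GKZ}. Chen \cite{Chen} improved them for large sets, by adapting Garaev's work \cite{Garaev} in prime fields. For $\sigma\ge 2/3$ the optimal bound is now known. It is the analogue of Garaev's bound, it is due to Fu and Ren \cite{FR}, and its sharpness was shown by M\'ath\'e and O'Regan \cite{MO}. A natural question is whether the bounds that hold above $2/3$ continue to hold down to $1/2$, which is where Chen's theorem stops and where Falconer's distance conjecture places its threshold. We show that for Hausdorff dimension they do not.

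We first fix some notation. We write $\dim$ for Hausdorff dimension, $|\cdot|$ for Lebesgue measure, $\#$ for cardinality, and $N_\delta(S)$ for the least number of $\delta$-balls covering $S$. We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ independent of $\delta$, and $X\asymp Y$ if $X\ll Y\ll X$. For $A\subset\R$ let
$$
A+A=\{x+y: x,y\in A\},\qquad AA=\{xy: x,y\in A\},
$$
and define $A+AA$ and $A+yA$ in the same way.

Let $A\subset[1,2]$ be compact with $\dim A=\sigma$. The sets $A+A$ and $AA$ can both have dimension $\sigma$, because they can be small at different scales \cite{MO}. Growth is therefore measured by $A+AA$, or by the product $(A+A)\times AA$; see the discussion in Cushman and O'Regan \cite{CO}. The best lower bounds come from the projection and Furstenberg set theorems of Ren and Wang \cite{RW}, which build on Orponen and Shmerkin \cite{OS1}:
\begin{equation}\label{eq:known1}
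\dim(A+AA)\ge \sup_{y\in A}\dim (A+yA)\ge \min\{3\sigma/2,\,1\},
\end{equation}
and, by the argument of Elekes \cite{Elekes},
\begin{equation}\label{eq:known2}
\dim\big((A+A)\times AA\big)\ge\min\{5\sigma/2,\,1+\sigma\}.
\end{equation}
Moreover, if $\sigma>2/3$ then $|A+yA|>0$ for some $y\in A$, by Falconer's exceptional set estimate \cite{Falconer82}; see also Erdo\u{g}an, Hart and Iosevich \cite{EHI}.

The natural guess is that the right hand sides of \eqref{eq:known1} and \eqref{eq:known2} can be raised to
\begin{equation}\label{eq:guess}
\min\{2\sigma,\,1\}\qquad\text{and}\qquad\min\{3\sigma,\,1+\sigma\},
\end{equation}
and that $|A+AA|>0$ as soon as $\sigma>1/2$. Recent work supports this. For Ahlfors regular $A$, the results of Orponen and Shmerkin \cite{OS2} give the first value in \eqref{eq:guess}, and for $\sigma\le1/2$ they give $N_\delta(A+A)N_\delta(AA)\ge\delta^{-3\sigma+o(1)}$. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} have weakened the regularity needed. Also, a proof of Falconer's distance conjecture has been released \cite{OAI}. Our main result is that the guess is false.

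\begin{theorem}\label{thm:main}
Let $0<\sigma<1$. There is a compact set $A\subset[1,2]$ with $\dim A=\sigma$ such that
\begin{enumerate}
\item[(i)] $\dim(A+AA)\le 15\sigma/8$;
\item[(ii)] $\dim\big((A+A)\times AA\big)\le 11\sigma/4$;
\item[(iii)] $\dim (A+yA)\le 3\sigma/2$ for every $y\in A$.
\end{enumerate}
\end{theorem}

By (i), the set $A+AA$ can have dimension less than $1$, and so measure zero, for every $\sigma<8/15$. By (ii), the bound $\min\{3\sigma,1+\sigma\}$ fails for every $\sigma<4/7$. Both ranges extend past $1/2$. Part (iii) matches \eqref{eq:known1}. So for the sets $A+yA$ with $y\in A$, the exponent $3/2$ and the threshold $2/3$ are both optimal.

The same method applies to dot products. For $E\subset\R^d$ and $y\in\R^d$ let
$$
y\cdot E=\{y\cdot x: x\in E\},\qquad E\cdot E=\{x\cdot y: x,y\in E\}.
$$
For $E=A\times A$ the second set is $AA+AA$. If $E$ is compact and $\dim E>(d+1)/2$, then $|y\cdot E|>0$ for some $y\in E$. Indeed, by \cite{Falconer82} the directions in which $E$ has a null projection form a set of dimension at most $d-\dim E$, while the directions of the points of $E$ form a set of dimension at least $\dim E-1$. See \cite{EHI, BMS} for related results. Iosevich and Senger \cite{IS} showed that $(d+1)/2$ is critical for the associated incidence estimate, but this does not give a null set of dot products. By analogy with distances one expects the true threshold to be $d/2$.

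\begin{theorem}\label{thm:dot}
Let $d\ge2$ and $1<s<(d+1)/2$. There is a compact set $E\subset[1,2]^d$ with $\dim E=s$ such that
$$
\dim(y\cdot E)\le\frac{2s-1}{d}<1\qquad\text{for every } y\in E.
$$
If $d=2$, we can arrange in addition that
$$
\dim(E\cdot E)\le s-\frac14 .
$$
\end{theorem}

Thus the threshold for pinned dot products is exactly $(d+1)/2$ in every dimension. In the plane the pinned bound $s-1/2$ is also optimal, by \cite[Theorem 1.2]{RW}. For $1<s<5/4$ the whole set $E\cdot E$ is null, so the planar analogue of Falconer's conjecture for dot products is false.

The proofs are elementary and have two steps. We first construct examples at a single scale $\delta$, allowing a different set for each variable. For (i), (ii) and the bound on $E\cdot E$, a point of these sets has a coarse part, visible at scale $\delta^{1/2}$, and a fine part. Up to an error $O(\delta)$, a polynomial is linear in the fine parts, with coefficients given by the coarse parts. We arrange that the coarse parts contribute just the amount predicted by \eqref{eq:guess}, or by the threshold $d/2$, while the fine parts resonate and contribute less. In the second step we build one set that imitates each example infinitely often on each tuple of its pieces.

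Several ingredients are borrowed. The resonance between a lattice and rational directions is classical \cite{KM, Falconer85}, and the pinned statements use only this resonance and the second step. The role of the scale $\delta^{1/2}$ is as in the train track example of \cite{KT}. Treating tuples of pieces one at a time is a device from the study of large sets avoiding patterns \cite{Keleti, Mathe, FP}. Multiplying a lattice by a geometric progression, as we do in Lemma~\ref{lem:unpinned}, goes back to Balog and Wooley \cite{BW}. That idea also underlies the disproof of the sum-product conjecture for finite sets by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, and the finite sets with $\#(A+AA)\le(\#A)^{2-c}$ found by Roche-Newton, Schildkraut and Warren \cite{RSW}. Those papers use number fields of large degree. Our examples use no algebraic number theory, and say nothing about finite sets.

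Two things are not achieved here. First, the unpinned thresholds are not determined. They lie in $[8/15,2/3]$ for $A+AA$, in $[4/7,2/3]$ for the bound $1+\sigma$, and in $[5/4,3/2]$ for planar dot products. Second, the examples behind Theorem~\ref{thm:main} use different sets for different variables. They do not refute the bound $N_\delta(A+A)N_\delta(AA)\ge\delta^{-\min\{3\sigma,1+\sigma\}+o(1)}$ for one $(\delta,\sigma)$-set at one scale. Lemma~\ref{lem:elekes} does show that, for $\sigma<4/7$, this bound cannot come from an estimate for the points $(x+y,xz)$ which is valid for three unrelated $(\delta,\sigma)$-sets.

\section{Preliminaries}

Throughout, $\delta$ runs through a fixed sequence tending to $0$, and
$$
t=\delta^{1/2}.
$$
Distances and balls in $\R^d$ are taken in the maximum norm, and cubes are closed and parallel to the axes.

Let $0<s<d$. An \emph{$s$-family} is a family of finite sets $P=P(\delta)\subset[1,2]^d$ for which there is a constant $C$ such that
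\begin{equation}\label{eq:F1}
\#(P\cap B(x,r))\le C(r/\delta)^s\qquad\text{for all } x\in\R^d,\ \delta\le r\le1,
\end{equation}
and
\begin{equation}\label{eq:F2}
\liminf_{\delta\to0}\ \delta^s\,\#(P\cap I)\ge C^{-1}|I|\qquad\text{for every cube } I\subset[1,2]^d.
\end{equation}
When $d=1$, the $\delta$-neighbourhood of $P$ is then a $(\delta,s)$-set in the sense of Katz and Tao, of measure $\asymp\delta^{1-s}$. An \emph{$s$-family at scale $t$} is defined in the same way, with $t$ in place of $\delta$.

Any set which is $c\delta^{s/d}$-separated, for a constant $c>0$, satisfies \eqref{eq:F1}, because
\begin{equation}\label{eq:sep}
(1+r\delta^{-s/d})^d\ll 1+r^d\delta^{-s}\ll(r/\delta)^s\qquad\text{for }\delta\le r\le1.
\end{equation}

For real numbers $V\ge U\ge1$ define the set of rescaled fractions
$$
\cF(U,V)=\Big\{\frac UV\cdot\frac pq:\ p,q\in\Z,\ U\le q\le2U,\ \gcd(p,q)=1\Big\}\cap[1,2].
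$$
The numerators that occur satisfy $0<p\le4V$.

\begin{lemma}\label{lem:basic}
The following are $s$-families.
\begin{enumerate}
\item[(a)] The grid $\delta^{s/d}\Z^d\cap[1,2]^d$.
\item[(b)] For $d=1$, the set $\{x\in[1,2]: g(x)\in\delta^s\Z\}$, where $g$ is a fixed $C^1$ function with $g'\ne0$ on $[1,2]$.
\item[(c)] For $d=1$, the set $\cF(U,V)$, where $V\ge U$, $UV=\delta^{-s}$, and $U\to\infty$ as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow at once from \eqref{eq:sep}. In (c), distinct points differ by at least $(U/V)(2U)^{-2}=\delta^s/4$, which gives \eqref{eq:F1}. Let $I\subset[1,2]$ be an interval. For fixed $q$, the numerators giving a point of $I$ are the integers coprime to $q$ in an interval of length $qV|I|/U$. By inclusion and exclusion there are $\varphi(q)V|I|/U+O(2^{\omega(q)})$ of them, where $\varphi$ is Euler's function and $\omega(q)$ is the number of primes dividing $q$. We have the standard estimates
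$$
\sum_{U\le q\le2U}\varphi(q)\gg U^2,\qquad \sum_{q\le 2U}2^{\omega(q)}\ll U\log (2U)=o(UV).
$$
Summing over $q$ gives \eqref{eq:F2}.
\end{proof}

The next lemma attaches a small grid to each point of a family. The spacing of the grid may depend on the point, and this freedom is important below.

\begin{lemma}\label{lem:two}
Let $Y$ be an $s$-family at scale $t$. For each $y\in Y$ let $\lambda_y\asymp t^{s/d}$, uniformly in $y$. Then
$$
P=\{y+tu:\ y\in Y,\ u\in\lambda_y\Z^d\cap[0,1]^d\}\cap[1,2]^d
$$
is an $s$-family.
\end{lemma}

\begin{proof}
Each $y$ has $\asymp t^{-s}$ vectors $u$. We count the pairs $(y,u)$ with $y+tu\in B(x,r)$. If $t\le r\le1$, there are $\ll(r/t)^s$ choices of $y$, and so $\ll(r/\delta)^s$ pairs. If $\delta\le r\le t$, there are $O(1)$ choices of $y$. For each of them, $u$ lies in a ball of radius $r/t\in[t,1]$, so \eqref{eq:sep} at scale $t$ leaves $\ll(r/\delta)^s$ choices of $u$. This proves \eqref{eq:F1}. It also shows that each point of $P$ comes from $O(1)$ pairs.

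Let $I$ be a cube and let $I'$ be the concentric cube of half the side length. For small $t$, every pair with $y\in I'$ gives a point of $I$. There are $\gg|I|t^{-2s}=|I|\delta^{-s}$ such pairs, with a constant independent of $I$. This proves \eqref{eq:F2}.
\end{proof}

We now pass from a single scale to Hausdorff dimension. Let $f:([1,2]^d)^m\to\R^k$ be Lipschitz and let $P_1,\dots,P_m$ be $s$-families. We call $(f;P_1,\dots,P_m)$ a \emph{model of exponent $\tau$} if
$$
N_\delta\big(f(P_1\times\dots\times P_m)\big)\ll\delta^{-\tau},
$$
and a \emph{pinned model of exponent $\tau$} if
$$
\max_{y\in P_m}N_\delta\big(f(P_1\times\dots\times P_{m-1}\times\{y\})\big)\ll\delta^{-\tau}.
$$
Let $E^{(m)}$ denote the set of $m$-tuples of pairwise distinct points of $E$.

\begin{lemma}\label{lem:cantor}
Fix $0<s<d$ and a finite nonempty list of models and pinned models, all made of $s$-families. There is a compact set $E\subset[1,2]^d$ with $\dim E=s$ and $\dim(E\times E)\le2s$ such that:
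\begin{enumerate}
\item[(a)] for each model in the list, $\dim f(E^{(m)})\le\tau$;
\item[(b)] for each pinned model in the list and each $y\in E$,
$$
\dim f\big(\{(x_1,\dots,x_m)\in E^{(m)}: x_m=y\}\big)\le\tau .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants depend only on the list. We construct finite collections $\cC_n$ of disjoint cubes of side $\delta_n$, and give each cube $I$ a mass $\mu(I)$. We start with $\cC_0=\{[1,2]^d\}$, $\delta_0=1$ and mass $1$.

A \emph{task} consists of a member $(f;P_1,\dots,P_m)$ of the list and an ordered tuple $(I_1,\dots,I_m)$ of distinct cubes from one collection $\cC_n$. We keep a queue of tasks. When $\cC_n$ has been built, we append its finitely many tasks to the queue. In building $\cC_{n+1}$ we perform the task at the front, and then move that task to the back. In this way every task is performed infinitely often.

\emph{The construction.} Suppose that $\cC_n$ is given and that the task at the front is $(f;P_1,\dots,P_m)$, $(I_1,\dots,I_m)$. Assign the family $P_i$ to every cube of $\cC_n$ inside $I_i$, and assign $P_1$ to the remaining cubes of $\cC_n$. If the queue is empty, assign any family from the list to all the cubes. Put
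$$
K_n=\max_{I\in\cC_n}\mu(I)\delta_n^{-d}.
$$
Divide each $I\in\cC_n$ into equal cubes $J$ of side $\ell_n$, where $\ell_n$ is so small that
\begin{equation}\label{eq:ell}
K_n\le\ell_n^{-1/(n+1)}.
\end{equation}
Share the mass of $I$ equally among these cubes, so that each has mass at most $K_n\ell_n^d$.

Now take $\delta=\delta_{n+1}<\ell_n/4$ in our fixed sequence. Let $J\subset I$ be one of the small cubes, let $J'$ be the concentric cube of half the side length, and let $P$ be the family assigned to $I$. If $\delta$ is small enough, then by \eqref{eq:F1} and \eqref{eq:F2} each set $P(\delta)\cap J'$ contains a $2\delta$-separated subset with $\gg\ell_n^d\delta^{-s}$ points. The cubes of side $\delta$ centred at these points are disjoint and lie in the interior of $J$. We share the mass of $J$ equally among them. These cubes, for all $J$, form $\cC_{n+1}$.

Let $E=\bigcap_n\bigcup_{I\in\cC_n}I$, and let $\mu$ be the probability measure on $E$ with the given masses.

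\emph{The dimension of $E$.} The centres of the cubes of $\cC_n$, $n\ge1$, belong to boundedly many sets satisfying \eqref{eq:F1} with $\delta=\delta_n$. So $\#\cC_n\ll\delta_n^{-s}$, which gives $\dim E\le s$ and $\dim(E\times E)\le2s$.

Each cube of $\cC_{n+1}$ has mass $\ll K_n\delta_{n+1}^s$. Together with \eqref{eq:ell} this gives
\begin{equation}\label{eq:K}
K_{n+1}\ll\delta_{n+1}^{\,s-d-1/(n+1)}.
\end{equation}
Let $n\ge1$. If $\delta_{n+1}\le r\le\ell_n$, then by \eqref{eq:F1} a ball of radius $r$ meets $\ll(r/\delta_{n+1})^s$ cubes of $\cC_{n+1}$. Hence, by \eqref{eq:ell},
$$
\mu(B(x,r))\ll K_nr^s\le r^{s-1/(n+1)}.
$$
If $\ell_n\le r\le\delta_n$, the ball meets $\ll(r/\ell_n)^d$ of the cubes $J$. Hence, by \eqref{eq:K} with $n$ in place of $n+1$,
$$
\mu(B(x,r))\ll K_nr^d\ll\delta_n^{\,s-d-1/n}r^d\le r^{s-1/n}.
$$
The mass distribution principle now gives $\dim E\ge s$.

\emph{The images.} Fix a task, and write $E_i=E\cap I_i$. Whenever this task is performed, say with $\delta=\delta_{n+1}$, every point of $E_i$ lies within $\delta$ of $P_i(\delta)$. Since $f$ is Lipschitz, for a model we get
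$$
N_\delta\big(f(E_1\times\dots\times E_m)\big)\ll\delta^{-\tau}.
$$
This holds for arbitrarily small $\delta$, so $\dim f(E_1\times\dots\times E_m)\le\tau$. In the same way, for a pinned model and any fixed $y\in E_m$ we get
$$
\dim f(E_1\times\dots\times E_{m-1}\times\{y\})\le\tau.
$$
The coordinates of any element of $E^{(m)}$ lie in distinct cubes of $\cC_n$ when $n$ is large. As there are countably many tasks, (a) and (b) follow.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section $d=1$ and $s=\sigma$. We take $\delta=Q^{-8/\sigma}$, where $Q\ge2$ runs through the integers. Thus
$$
\delta^{-\sigma}=Q^8,\qquad t^{-\sigma}=Q^4.
$$
Let
$$
X=\Big\{\frac a{Q^4}+t\,\frac j{Q^4}:\ a,j\in\Z,\ Q^4\le a\le2Q^4,\ 0\le j\le Q^4\Big\}\cap[1,2].
$$
By Lemma~\ref{lem:basic}(a) at scale $t$ and Lemma~\ref{lem:two}, $X$ is a $\sigma$-family.

We begin with the example for $x+yz$. The coarse and fine parts of $y$ are given the same denominator. This denominator is small enough that adding $x$ does not increase the order of magnitude of either numerator.

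\begin{lemma}\label{lem:xyz}
There is a $\sigma$-family $Y$ such that
$$
N_\delta(X+YY)\ll\delta^{-15\sigma/8}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(c), $\cF(Q,Q^3)$ is a $\sigma$-family at scale $t$. Its points have the form $p/(Q^2q)$, with $Q\le q\le2Q$ and $p\ll Q^3$. To such a point we attach the spacing $1/(Q^3q)\asymp Q^{-4}$. Let $Y$ be the $\sigma$-family given by Lemma~\ref{lem:two}. Any two points $y,z\in Y$ can be written as
$$
y=\frac p{Q^2q}+t\,\frac k{Q^3q},\qquad z=\frac{p'}{Q^2q'}+t\,\frac{k'}{Q^3q'},
$$
with integers $k,k'\ll Q^4$. Since $t^2=\delta$, we have
$$
yz=\frac{pp'}{Q^4qq'}+t\,\frac{pk'+p'k}{Q^5qq'}+O(\delta).
$$
Adding $x=(a+tj)/Q^4\in X$, we obtain
$$
x+yz=\frac{aqq'+pp'}{Q^4qq'}+t\,\frac{Qjqq'+pk'+p'k}{Q^5qq'}+O(\delta).
$$
There are $O(Q^2)$ pairs $(q,q')$. The first numerator is an integer of size $O(Q^6)$, and the second is an integer of size $O(Q^7)$. Therefore
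$$
N_\delta(X+YY)\ll Q^{2+6+7}=Q^{15}=\delta^{-15\sigma/8}.\qedhere
$$
\end{proof}

Next we treat the points $(x+y,xz)$, which are the points used in Elekes' argument.

\begin{lemma}\label{lem:elekes}
There are $\sigma$-families $W$ and $Z$ such that
$$
N_\delta\big(\{(x+y,\,xz):\ x\in W,\ y\in X,\ z\in Z\}\big)\ll\delta^{-11\sigma/4}.
$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:two} twice. For $W$ we use the coarse set $\cF(Q^2,Q^2)$ and the constant spacing $Q^{-4}$. For $Z$ we use the coarse set $Q^{-4}\Z\cap[1,2]$, and attach the spacing $z_0Q^{-4}$ to the point $z_0$. Thus points $x\in W$, $y\in X$ and $z\in Z$ have the form
$$
x=\frac pq+t\,\frac i{Q^4},\qquad y=y_0+t\,\frac j{Q^4},\qquad z=z_0\Big(1+t\,\frac l{Q^4}\Big),
$$
with integers $p,q\asymp Q^2$ and $i,j,l\ll Q^4$. Hence
$$
x+y=\frac pq+y_0+t\,\frac{i+j}{Q^4},\qquad
xz=\frac{pz_0}{q}+tz_0\,\frac{qi+pl}{qQ^4}+O(\delta).
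$$
There are $O(Q^{12})$ choices of the coarse parts $(p/q,y_0,z_0)$. The integer $i+j$ has size $O(Q^4)$, and the integer $qi+pl$ has size $O(Q^6)$. So the covering number is $\ll Q^{22}=\delta^{-11\sigma/4}$.
\end{proof}

The pinned example needs only one scale.

\begin{lemma}\label{lem:pin}
Let $L=Q^{-8}\Z\cap[1,2]$ and $F=\cF(Q^4,Q^4)$. These are $\sigma$-families, and $\#(L+yL)\ll\delta^{-3\sigma/2}$ uniformly in $y\in F$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:basic}. If $y=p/q\in F$, then $L+yL$ lies in $(qQ^8)^{-1}\Z\cap[2,6]$. This set has $\ll Q^{12}$ points.
\end{proof}

We can now prove Theorem~\ref{thm:main}. Lemmas~\ref{lem:xyz} and \ref{lem:elekes} give models for
$$
x+yz\quad\text{and}\quad(x+y,\,xz),
$$
of exponents $15\sigma/8$ and $11\sigma/4$. Lemma~\ref{lem:pin} gives a pinned model for $(x,z,y)\mapsto x+yz$ of exponent $3\sigma/2$.

Some simpler models are needed to deal with coincidences among the variables. For a function $g$ as in Lemma~\ref{lem:basic}(b), let $P_g$ be the corresponding $\sigma$-family. The expression $g(x)+h(y)$ takes $O(\delta^{-\sigma})$ values on $P_g\times P_h$. Taking for $g$ and $h$ the functions $x$, $x^2$, $\log x$ and $\log(1+x)$, we obtain models of exponent $\sigma$ for
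$$
x+y^2\quad\text{and}\quad x(1+y),
$$
and models of exponent $2\sigma$ for
$$
(x+y,\,zw),\qquad(x+y,\,z^2),\qquad(2x,\,zw).
$$
Let $A$ be the set given by Lemma~\ref{lem:cantor} for this list. Then $\dim A=\sigma$ and $\dim(A\times A)\le2\sigma$.

(i) Consider $x+yz$ with $x,y,z\in A$. The triples of distinct points give a set of dimension at most $15\sigma/8$. If exactly two of the points coincide, the value has the form $u+v^2$ or $u(1+v)$ with $u,v\in A$ distinct. If all three coincide, it has the form $u+u^2$. Each of these cases gives a set of dimension at most $\sigma$.

(ii) Consider $(x+y,zw)$ with $x,y,z,w\in A$. The quadruples of distinct points give a set of dimension at most $2\sigma$. The quadruples with at most two distinct entries give finitely many Lipschitz images of $A\times A$, again of dimension at most $2\sigma$. Otherwise there are exactly three distinct entries. If $x=y$ or $z=w$, the models above bound the dimension by $2\sigma$. In the remaining cases one of $x,y$ equals one of $z,w$. The point then has the form $(u+v,uv')$ with $u,v,v'\in A$ distinct, and such points form a set of dimension at most $11\sigma/4$.

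(iii) Fix $y\in A$, and consider $x+yz$ with $x,z\in A$. The pairs for which $x,y,z$ are distinct give a set of dimension at most $3\sigma/2$. The other values lie in $(1+y)A$, $y+yA$ or $A+y^2$, and these sets have dimension $\sigma$. This completes the proof. \qed

\section{Proof of Theorem \ref{thm:dot}}

In this section $d\ge2$ and $1<s<(d+1)/2$, and $\delta$ runs through the powers of $1/2$. We first construct families lying on rays with rational directions. An integer vector is \emph{primitive} if its coordinates have greatest common divisor $1$.

\begin{lemma}\label{lem:cone}
Let $Q=\delta^{-(s-1)/d}$, and let $\mathcal V$ be the set of primitive vectors $v=(v',q)\in\Z^{d-1}\times\Z$ with $Q\le q\le2Q$. For each $v\in\mathcal V$ let $R_v$ be a $c\delta$-separated and $C\delta$-dense subset of $[1,2]$, where $c,C>0$ are fixed. Then
$$
P=\Big\{\frac rq\,v:\ v=(v',q)\in\mathcal V,\ r\in R_v\Big\}\cap[1,2]^d
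$$
is an $s$-family.
\end{lemma}

\begin{proof}
The map $(w,r)\mapsto r(w,1)$ is a diffeomorphism from an open subset of $\R^{d-1}\times\R$ onto a neighbourhood of $[1,2]^d$. In these coordinates the points of $P$ are the pairs $(v'/q,r)$. Distinct vectors of $\mathcal V$ give distinct values of $v'/q$, and these values are $(2Q)^{-2}$-separated.

Let $\delta\le\rho\le1$, and let $n(\rho)$ be the largest number of $v\in\mathcal V$ with $v'/q$ in one ball of radius $\rho$. An interval of length $O(\rho)$ contains $\ll\rho/\delta$ points of $R_v$. So for \eqref{eq:F1} it is enough to show that
\begin{equation}\label{eq:n}
n(\rho)\ll(\rho/\delta)^{s-1}=\rho^{s-1}Q^d.
\end{equation}
If $\rho\le Q^{-2}$, then $n(\rho)\ll1$ by separation, and \eqref{eq:n} holds. If $\rho>Q^{-2}$, counting each denominator separately gives
$$
n(\rho)\ll Q(1+\rho Q)^{d-1}\ll Q+\rho^{d-1}Q^d.
$$
The second term is at most $\rho^{s-1}Q^d$. So is the first, because $2(s-1)\le d-1$ gives $\rho^{s-1}Q^d\ge Q^{d-2(s-1)}\ge Q$. This proves \eqref{eq:n}.

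In the coordinates $(w,r)$, a cube $I\subset[1,2]^d$ contains a product $\Omega\times J$ of a cube and an interval with $|\Omega||J|\gg|I|$. By M\"obius inversion, the primitive vectors have density $1/\zeta(d)$ in large dilates of any convex body. Hence for small $\delta$ there are $\gg|\Omega|Q^d$ vectors $v\in\mathcal V$ with $v'/q\in\Omega$. Each of them gives $\gg|J|/\delta$ points of $P\cap I$. Since $Q^d/\delta=\delta^{-s}$, this proves \eqref{eq:F2}.
\end{proof}

\begin{lemma}\label{lem:pindot}
There is a pinned model of exponent $(2s-1)/d$ for $(x,y)\mapsto x\cdot y$.
\end{lemma}

\begin{proof}
Let $P_1=\delta^{s/d}\Z^d\cap[1,2]^d$, and let $P_2$ be the family of Lemma~\ref{lem:cone} with $R_v=\delta\Z\cap[1,2]$. Fix $y=rv/q\in P_2$. For $x\in P_1$ we have $x\cdot y=(r/q)(x\cdot v)$, where $x\cdot v$ is a multiple of $\delta^{s/d}$ of size $O(Q)$. So $x\cdot y$ takes $\ll Q\delta^{-s/d}=\delta^{-(2s-1)/d}$ values.
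\end{proof}

For unpinned dot products in the plane we combine two scales. Most of the coarse entropy is placed in a geometric progression along each ray. This progression multiplies all the dot products by a common set of factors, so it does not disturb the resonance of the fine parts.

\begin{lemma}\label{lem:unpinned}
Let $d=2$. There is an $s$-family $P$ with
$$
N_\delta(P\cdot P)\ll\delta^{-(s-1/4)}.
$$
\end{lemma}

\begin{proof}
Put
$$
Q=t^{-(s-1)/2},\qquad M=t^{-s/2},\qquad G=\{e^{tn}: n\in\Z\}.
$$
Apply Lemma~\ref{lem:cone} at scale $t$, with $R_v=(q/Q)G\cap[1,2]$. We obtain an $s$-family at scale $t$ whose points have the form $gv/Q$, where $g\in G\cap[1/2,2]$, $v\in\Z^2$ and $|v|\ll Q$. To this point we attach the spacing $g/M\asymp t^{s/2}$. Let $P$ be the $s$-family given by Lemma~\ref{lem:two}. Any two points of $P$ have the form
$$
x=g\Big(\frac vQ+t\,\frac uM\Big),\qquad \tilde x=\tilde g\Big(\frac{\tilde v}Q+t\,\frac{\tilde u}M\Big),
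$$
with $u,\tilde u\in\Z^2$ of size $O(M)$. Hence
$$
x\cdot\tilde x=g\tilde g\Big(\frac{v\cdot\tilde v}{Q^2}+t\,\frac{v\cdot\tilde u+\tilde v\cdot u}{QM}\Big)+O(\delta).
$$
The factor $g\tilde g$ lies in $G\cap[1/4,4]$, so it takes $O(1/t)$ values. The two numerators are integers of sizes $O(Q^2)$ and $O(QM)$. Therefore
$$
N_\delta(P\cdot P)\ll t^{-1}Q^3M=t^{-(2s-1/2)}=\delta^{-(s-1/4)}.\qedhere
$$
\end{proof}

To prove Theorem~\ref{thm:dot}, apply Lemma~\ref{lem:cantor} to the pinned model of Lemma~\ref{lem:pindot}. When $d=2$, add to the list the models $(x\cdot y;P,P)$ and $(x\cdot x;P)$, which have exponent $s-1/4$ by Lemma~\ref{lem:unpinned}. Let $E$ be the resulting set, so that $\dim E=s$.

For each $y\in E$, the set $y\cdot(E\setminus\{y\})$ has dimension at most $(2s-1)/d$, and $y\cdot E$ contains at most one further point. When $d=2$, the set $E\cdot E$ is the union of
$$
\{x\cdot y:\ (x,y)\in E^{(2)}\}\qquad\text{and}\qquad\{x\cdot x:\ x\in E\},
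$$
and both sets have dimension at most $s-1/4$. \qed

\begin{thebibliography}{99}

\bibitem{BW} A. Balog and T. D. Wooley, A low-energy decomposition theorem, \emph{Q. J. Math.} 68 (2017), 207--226.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, The sum-product conjecture is false for real numbers, arXiv:2605.28781.

\bibitem{Bourgain} J. Bourgain, On the Erd\H{o}s--Volkmann and Katz--Tao ring conjectures, \emph{Geom. Funct. Anal.} 13 (2003), 334--365.

\bibitem{BMS} P. Bright, C. Marshall and S. Senger, Pinned dot product set estimates, preprint, 2024.

\bibitem{Chen} C. Chen, Discretized sum-product for large sets, arXiv:1901.09459.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, Spread-out Furstenberg sets II: general configurations and fractal restricted projections, arXiv:2610.13682.

\bibitem{CO} A. Cushman and W. O'Regan, A note on the sum-product problem for fractal sets, arXiv:2604.21949.

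\bibitem{EM} G. A. Edgar and C. Miller, Borel subrings of the reals, \emph{Proc. Amer. Math. Soc.} 131 (2003), 1121--1129.

\bibitem{Elekes} G. Elekes, On the number of sums and products, \emph{Acta Arith.} 81 (1997), 365--367.

\bibitem{EHI} B. Erdo\u{g}an, D. Hart and A. Iosevich, Multi-parameter projection theorems with applications to sums-products and finite point configurations in the Euclidean setting, arXiv:1106.5544.

\bibitem{EV} P. Erd\H{o}s and B. Volkmann, Additive Gruppen mit vorgegebener Hausdorffscher Dimension, \emph{J. Reine Angew. Math.} 221 (1966), 203--208.

\bibitem{Falconer82} K. J. Falconer, Hausdorff dimension and the exceptional set of projections, \emph{Mathematika} 29 (1982), 109--115.

\bibitem{Falconer85} K. J. Falconer, On the Hausdorff dimensions of distance sets, \emph{Mathematika} 32 (1985), 206--212.

\bibitem{FP} R. Fraser and M. Pramanik, Large sets avoiding patterns, \emph{Anal. PDE} 11 (2018), 1083--1111.

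\bibitem{FR} Y. Fu and K. Ren, Incidence estimates for $\alpha$-dimensional tubes and $\beta$-dimensional balls in $\R^2$, \emph{J. Fractal Geom.} 11 (2024), 1--30.

\bibitem{Garaev} M. Z. Garaev, The sum-product estimate for large subsets of prime fields, \emph{Proc. Amer. Math. Soc.} 136 (2008), 2735--2739.

\bibitem{GKZ} L. Guth, N. H. Katz and J. Zahl, On the discretized sum-product problem, arXiv:1804.02475.

\bibitem{IS} A. Iosevich and S. Senger, Falconer-type estimates for dot products, \emph{Bull. Hellenic Math. Soc.} 64 (2020), 98--110.

\bibitem{KT} N. H. Katz and T. Tao, Some connections between Falconer's distance set conjecture and sets of Furstenburg type, \emph{New York J. Math.} 7 (2001), 149--187.

\bibitem{KM} R. Kaufman and P. Mattila, Hausdorff dimension and exceptional sets of linear transformations, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 1 (1975), 387--392.

\bibitem{Keleti} T. Keleti, A 1-dimensional subset of the reals that intersects each of its translates in at most a single point, \emph{Real Anal. Exchange} 24 (1998/99), 843--844.

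\bibitem{Mathe} A. M\'ath\'e, Sets of large dimension not containing polynomial configurations, \emph{Adv. Math.} 316 (2017), 691--709.

\bibitem{MO} A. M\'ath\'e and W. O'Regan, Discretised sum-product theorems by Shannon-type inequalities, preprint, 2023.

\bibitem{OAI} OpenAI, The Falconer distance conjecture in all dimensions, preprint, September 2026.

\bibitem{OS1} T. Orponen and P. Shmerkin, Projections, Furstenberg sets, and the $ABC$ sum-product problem, arXiv:2301.10199.

\bibitem{OS2} T. Orponen and P. Shmerkin, Spread-out Furstenberg sets I: the sticky case, arXiv:2610.13677.

\bibitem{RW} K. Ren and H. Wang, Furstenberg sets estimate in the plane, arXiv:2308.08819.

\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, More sum-product type counterexamples: products with shifts and $AA+A$, arXiv:2606.24583.

\end{thebibliography}

\end{document}
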